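\documentclass[12pt]{article}

\usepackage[a4paper]{geometry}
\usepackage{amsthm,amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\ParL}{\oplus\mathrm{L}}

\title{Linear equations for unimodularity:\\ circle graphs and regular matroids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that a $\{0,\pm1\}$ matrix is totally unimodular if and only if an
explicit polynomial-size system of linear equations over $GF(2)$ has a
solution. The system belongs to a sequence whose first member, in its form for
graphs, is equivalent to Naji's system for circle graphs. It follows that total
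unimodularity can be tested in $\mathrm{NC}^2$, and that recognizing regular
matroids among binary matroids is $\ParL$-complete.
\end{abstract}

\section{Introduction}

Let $G$ be a simple graph. An \emph{orientation} of $G$ is a skew-symmetric
$\{0,\pm1\}$ matrix that reduces modulo 2 to the adjacency matrix of $G$. An
integer matrix is \emph{totally unimodular} if all its minors lie in
$\{0,\pm1\}$, and a square one is \emph{principally unimodular} if all its
principal minors do. The graphs with principally unimodular orientations are
those that represent regular delta-matroids. They include two classical
families. One consists of the fundamental graphs of regular matroids. The other
consists of the \emph{circle graphs}, i.e., the interlacement graphs of Euler
systems of 4-regular graphs \cite{Bu}.

Both families have been studied for decades. Bouchet characterized circle
graphs by three excluded vertex-minors \cite{Bco}, and showed that $G$ is a
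circle graph exactly when every graph locally equivalent to $G$ has a
principally unimodular orientation (see \cite{Ge}). Brijder and Traldi
\cite{BT2,BT3} turned these results into characterizations by isotropic
matroids and their representations. On the matroid side, Seymour \cite{Se}
proved that regular matroids are assembled from graphic matroids, cographic
matroids and copies of the ten-element matroid $R_{10}$. The standard
polynomial-time tests for total unimodularity, such as Truemper's \cite{Tru},
work by finding this decomposition.

Circle graphs have a characterization of quite a different kind. Naji \cite{N}
wrote down a system of linear equations over $GF(2)$ that is solvable if and
only if $G$ is a circle graph; see \cite{GL,Tra} for later proofs. By a theorem
of de Fraysseix \cite{F}, the bipartite case of Naji's theorem characterizes
planar matroids. Geelen and Gerards \cite{GG} extended that case to graphic
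matroids. Our purpose is to explain Naji's equations in terms of
unimodularity, and to use the explanation to reach all regular matroids.

We need some notation. Let $B$ be an $X\times Y$ matrix with entries in
$\{0,\pm1\}$. Take an indeterminate $y_i$ for each row $i\in X$ and an
indeterminate $x_j$ for each column $j\in Y$. For $i\in X$ let $Q_i$ be the
reduction modulo 2 of the integer polynomial
\begin{equation}\label{eq:Q}
\frac12\Bigl(\Bigl(\sum_j B_{ij}x_j\Bigr)^2-\sum_j B_{ij}x_j^2\Bigr)
=\sum_{j<k}B_{ij}B_{ik}x_jx_k+\sum_{j:\,B_{ij}=-1}x_j^2 .
\end{equation}
(This is essentially the carry polynomial of Witt vector addition.) For
$r\in\{1,2,4,\ldots\}$ define a polynomial and an ideal of $GF(2)[x,y]$ by
\[
c_r(B)=\sum_{i\in X}y_i^{\,r}Q_i,\qquad
\fa(B)=\bigl(\,y_i(Bx)_i,\ x_j(B^Ty)_j\ \bigm|\ i\in X,\ j\in Y\,\bigr).
\]
The ideal $\fa(B)$ is the \emph{ideal of pairs} of Denham and Steiner
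\cite{DS}, taken over $GF(2)$. Here is our main result.

\begin{theorem}\label{main}
Let $B$ be a $\{0,\pm1\}$ matrix, and let $M$ be the binary matroid represented
by $(I\ \ B)$ modulo $2$.
\begin{enumerate}
\item $c_4(B)\in\fa(B)$ if and only if $B$ is totally unimodular.
\item $c_2(B)\in\fa(B)$ if and only if $B$ is totally unimodular and $M$ has no
$R_{10}$ minor.
\end{enumerate}
\end{theorem}

These membership conditions are systems of linear equations. Indeed $c_r(B)$
has bidegree $(2,r)$ in $(x,y)$ and the generators of $\fa(B)$ have bidegree
$(1,1)$. So $c_r(B)\in\fa(B)$ if and only if
\begin{equation}\label{eq:system}
c_r(B)=\sum_{i\in X}\Lambda_i\,y_i(Bx)_i+\sum_{j\in Y}\Lambda_j\,x_j(B^Ty)_j
\end{equation}
for some forms $\Lambda_e$ of bidegree $(1,r-1)$, and \eqref{eq:system} is
linear in the coefficients of these forms. (Searching for Nullstellensatz
certificates in this way is a familiar method; see \cite{DLMM} for instance.)
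For $r=4$ and $N=|X|+|Y|$ there are $O(N^6)$ equations in $O(N^5)$ unknowns.

The ``only if'' half of part 1 is a direct consequence of Camion's criterion
for total unimodularity \cite{C}, which has exponentially many conditions. The
content of the theorem is that whenever these conditions hold, they all follow
from one polynomial identity of degree six.

Negating the entry $B_{ij}\neq0$ adds $y_i^rx_j^2$ to $c_r(B)$ and does not
change $\fa(B)$. Hence the signs may be treated as further unknowns.

\begin{corollary}\label{regular}
Let $B$ be a $\{0,1\}$ matrix. The binary matroid represented by $(I\ \ B)$ is
regular if and only if there are $s_{ij}\in GF(2)$ such that
\[
c_4(B)+\sum_{B_{ij}=1}s_{ij}\,y_i^4x_j^2\in\fa(B).
\]
The solutions $s$ correspond exactly to the totally unimodular signings of $B$.
\end{corollary}

\begin{corollary}\label{complexity}
Testing total unimodularity is in $\ParL$, and hence in $\mathrm{NC}^2$ and in
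deterministic space $O(\log^2N)$. Deciding whether a matrix over $GF(2)$
represents a regular matroid is $\ParL$-complete.
\end{corollary}

We know of no earlier $\mathrm{NC}$ algorithm for total unimodularity. Our test
looks for no separations and constructs no graphs, although Seymour's theorem
is used to prove it correct. As a sequential algorithm it is slower than
Truemper's.

We now return to graphs. If $A$ is an orientation of $G$, let $\fb(A)$ be the
ideal generated by $\fa(A)$ and the polynomials $x_v(Ax)_v$ and $y_v(Ay)_v$
with $v\in V(G)$. In Section~\ref{sec:camion} we extend Camion's criterion to
skew-symmetric matrices. The extension shows that $A$ is principally unimodular
if $c_r(A)\in\fb(A)$ and no $4\times4$ principal minor of $A$ equals $9$. Define
the \emph{level} of $G$ to be the least $r\in\{1,2,4,\ldots\}$ such that
$c_r(A)\in\fb(A)$ for some orientation $A$, or $\infty$ if there is no such
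$r$.

\begin{theorem}\label{circle}
A simple graph is a circle graph if and only if it has level $1$.
\end{theorem}

We prove this by showing that the equations of level 1 are equivalent to
Naji's. For bipartite graphs all the levels can now be identified.

\begin{corollary}\label{levels}
Let $G$ be a fundamental graph of a binary matroid $M$. Then the level of $G$ is
\begin{itemize}
\item $1$ if $M$ is planar,
\item $2$ if $M$ is regular and not planar, and has no $R_{10}$ minor,
\item $4$ if $M$ is regular and has an $R_{10}$ minor, and
\item $\infty$ if $M$ is not regular.
\end{itemize}
\end{corollary}

Theorem~\ref{circle} is proved in Section~\ref{sec:circle}. The proof of
Theorem~\ref{main} occupies Sections~\ref{sec:potentials}--\ref{sec:proof}. Its
starting point is that the differential of $c_2(B)$ depends only on the matroid
$M$, and is additive under matroid sums. Section~\ref{sec:recognition} contains
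the proof of Corollary~\ref{complexity}, and a question about non-bipartite
graphs that we have not been able to answer.

\section{Eulerian submatrices}\label{sec:camion}

\subsection{Total unimodularity}

A submatrix of a $\{0,\pm1\}$ matrix is \emph{Eulerian} if all its row sums and
column sums are even.

\begin{theorem}[\cite{C}]\label{camion}
A $\{0,\pm1\}$ matrix is totally unimodular if and only if the sum of the
entries of every Eulerian submatrix is divisible by $4$.
\end{theorem}

A point $(x,y)$ with coordinates in $GF(2)$ selects a set of columns and a set
of rows of $B$. It is a zero of $\fa(B)$ exactly when the selected submatrix is
Eulerian. If $n_i$ denotes the sum of row $i$ of that submatrix, then by
\eqref{eq:Q} the value of $c_r(B)$ is
\begin{equation}\label{eq:value}
\sum_i\frac{n_i^2-n_i}{2}\equiv\frac12\sum_in_i\pmod 2.
\end{equation}
So Camion's theorem may be restated as follows.

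\begin{corollary}\label{points}
For each $r$, the matrix $B$ is totally unimodular if and only if $c_r(B)$
vanishes at every zero of $\fa(B)$ with coordinates in $GF(2)$.
\end{corollary}

\subsection{Principal unimodularity}

Let $A$ be an orientation of $G$. Call a pair $(S,S')$ of subsets of $V(G)$
\emph{Eulerian} if each vertex of $S\cup S'$ has an even number of neighbors in
$S$ and an even number in $S'$. These pairs are the zeros of $\fb(A)$ over
$GF(2)$.

\begin{theorem}\label{camionPU}
An orientation $A$ is principally unimodular if and only if it satisfies both
of the following conditions.
\begin{enumerate}
\item No $4\times4$ principal minor of $A$ equals $9$.
\item For every Eulerian pair $(S,S')$, the sum $\sum_{v\in S',\,w\in S}A_{vw}$
is divisible by $4$.
\end{enumerate}
\end{theorem}

\begin{proof}
Suppose $A$ is principally unimodular, and let $x,y$ be the incidence vectors
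of an Eulerian pair $(S,S')$. The skew-symmetric matrix $A'=A[S\cup S']$ has a
nonsingular principal submatrix whose order is the rank of $A'$. That submatrix
is unimodular, so the nonzero invariant factors of $A'$ all equal 1. As $A'x$
is even, it follows that $x=x'+2w$ for integer vectors $x',w$ with $A'x'=0$.
Then $y^TA'x=2y^TA'w$ is divisible by 4, because $y^TA'$ is even.

Conversely, assume both conditions. We first check that no principal minor is
congruent to 4 modulo 8. If $\det A[W]\equiv4\pmod8$, then the normal form for
integral alternating forms provides $x,y\in\mathbb Z^W$ and $d\equiv2\pmod4$
such that $y^TA[W]x=d$ and both $A[W]x$ and $A[W]y$ are divisible by $d$. Adding
even vectors to $x$ and $y$ does not change $y^TA[W]x$ modulo 4. So the sets of
odd coordinates of $x$ and $y$ violate condition 2.

Let $\mathcal A$ be the class of integral skew-symmetric matrices in which all
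principal minors of orders 2 and 4 lie in $\{0,1\}$ and no principal minor is
congruent to 4 modulo 8. A skew-symmetric $4\times4$ matrix with entries in
$\{0,\pm1\}$ has determinant $0$, $1$, $4$ or $9$, so $A\in\mathcal A$.

Given $A\in\mathcal A$ and $A_{uv}\neq0$, pivoting on $\{u,v\}$ yields an
integral skew-symmetric matrix $A'$ with
$\det A'[W]=\det A[W\mathbin{\triangle}\{u,v\}]$ for all $W$ (see \cite{BCG}).
We claim that $A'\in\mathcal A$. The formula shows that $A'$ has entries in
$\{0,\pm1\}$ and no principal minor congruent to 4 modulo 8. So the claim can
fail only if $A$ has a $6\times6$ principal submatrix $C$ with $\det C=9$.

Put $D=3C^{-1}$. By Jacobi's identity for complementary minors, $D$ has entries
in $\{0,\pm1\}$, and deleting rows and columns $i,j$ from $D$ leaves a matrix of
determinant $9C_{ij}^2$. Fix an index $i$, and let $W$ be the set of the other
five. As $CD=3I$, row $i$ of $C$ has at least three nonzero entries. Hence at
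least three $4\times4$ principal submatrices of $D[W]$ have determinant 9. These
have no zero off the diagonal, and together they cover $D[W]$. Thus all five
$4\times4$ principal submatrices of $D[W]$ have odd Pfaffians, and so all five
have determinant 9. Write $W=\{0,\ldots,4\}$, and negate rows and matching
columns so that $D_{0j}=1$ for $j=1,\ldots,4$. For distinct $j,k\in\{2,3,4\}$
the Pfaffian on $\{0,1,j,k\}$ is $D_{jk}-D_{1k}+D_{1j}=\pm3$, so
$D_{1j}=-D_{1k}$. Three signs cannot be pairwise opposite, and the claim is
proved.

Finally, if $A[W]$ is nonsingular and nonempty, choose $u,v\in W$ with
$A_{uv}\neq0$. Then $\det A[W]=\det A'[W-\{u,v\}]$, which equals 1 by induction
on $|W|$.
\end{proof}

By \eqref{eq:value}, condition 2 holds whenever $c_r(A)\in\fb(A)$. Condition 1
concerns only the $K_4$ subgraphs of $G$. The orientation it excludes also
appears in Geelen and Lee's analysis of Naji's equations \cite{GL}.

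\section{Characterizing circle graphs by cubic identities}\label{sec:circle}

Let $(a_{vw})$ be the adjacency matrix of $G$ over $GF(2)$. We use Naji's
theorem in the following form.

\begin{theorem}[\cite{N}; see \cite{GL}]\label{naji}
$G$ is a circle graph if and only if there are $b_{vw}\in GF(2)$, for $v\neq w$,
such that $b_{vw}+b_{wv}=1$ for every edge $vw$, and
\begin{equation}\label{eq:naji}
a_{vi}(b_{vj}+b_{ij})+a_{vj}(b_{vi}+b_{ji})+a_{ij}(b_{iv}+b_{jv})
=a_{vi}a_{vj}+a_{vi}a_{ij}+a_{vj}a_{ij}
\end{equation}
for all distinct vertices $v,i,j$.
\end{theorem}

To recover the usual statement, write $b_{vw}=\beta(w,v)$. Given the edge
equations, \eqref{eq:naji} is Naji's second equation when $\{v,i,j\}$ spans one
edge, and his third when it spans two. In the other cases it holds
automatically.

\begin{proof}[Proof of Theorem~\ref{circle}]
Describe an orientation $A$ by setting $s_{vi}=1$ if $A_{vi}=-1$, and
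$s_{vi}=0$ otherwise. By homogeneity, $c_1(A)\in\fb(A)$ if and only if there are
matrices $\lambda,\mu,\kappa$ over $GF(2)$ with
\[
c_1(A)=\sum_{v,j}\bigl(\lambda_{vj}\,y_v(Ax)_vx_j+\mu_{vj}\,x_v(Ay)_vx_j
+\kappa_{vj}\,x_v(Ax)_vy_j\bigr).
\]
Comparing the coefficients of $y_vx_ix_j$ and $y_vx_i^2$ turns this into
\begin{align}
a_{vi}a_{vj}&=a_{vi}(\lambda_{vj}+\mu_{ij})+a_{vj}(\lambda_{vi}+\mu_{ji})
+a_{ij}(\kappa_{iv}+\kappa_{jv})\qquad(i\neq j),\label{eq:E1}\\
s_{vi}&=a_{vi}(\lambda_{vi}+\mu_{ii}).\label{eq:E2}
\end{align}
The case $j=v$ of \eqref{eq:E1} says that
\begin{equation}\label{eq:E3}
\mu_{iv}+\kappa_{iv}=\lambda_{vv}+\kappa_{vv}\quad\text{for every edge }vi.
\end{equation}

Suppose $G$ is a circle graph, and let $b$ be as in Theorem~\ref{naji}, with
zero diagonal. Put $\lambda=\mu=b$ and $\kappa=b+a+I$. For distinct $v,i,j$,
equation \eqref{eq:E1} is \eqref{eq:naji}. Both sides of \eqref{eq:E3} equal 1.
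Equation \eqref{eq:E2} defines an orientation, because $b_{vi}+b_{iv}=1$ on
edges. So $G$ has level 1.

Conversely, suppose \eqref{eq:E1} and \eqref{eq:E2} hold for an orientation.
Put $\nu=\lambda+\mu+\kappa$ and $b_{vj}=\nu_{vj}+\nu_{jj}$. For three distinct
vertices, add the three instances of \eqref{eq:E1} in which each of them plays
the role of $v$. The result is \eqref{eq:naji} with $\nu$ in place of $b$, and
$\nu_{vj}+\nu_{ij}=b_{vj}+b_{ij}$. For an edge $vi$, equation \eqref{eq:E2}
gives $\lambda_{vi}+\lambda_{iv}+\mu_{ii}+\mu_{vv}=1$. Adding the two instances
of \eqref{eq:E3} for this edge gives $b_{vi}+b_{iv}=1$. By Theorem~\ref{naji},
$G$ is a circle graph.
\end{proof}

The same comparison of coefficients applies to the condition
$c_1(B)\in\fa(B)$ for a rectangular matrix, with $\kappa$ absent. Eliminating
$\lambda$ and the signs then leads to the equations of Geelen and Gerards
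\cite{GG} for the dual of $M$. We do not use this observation below.

\section{Potentials of binary matroids}\label{sec:potentials}

\subsection{Exact and weakly exact matroids}

Let $M$ be a binary matroid on $E$. Choose bases $(z^a)$ and $(w^b)$ of its
cycle space and its cocycle space. The \emph{generic cycle} and \emph{generic
cocycle} of $M$ are $x=\sum\xi_az^a$ and $y=\sum\eta_bw^b$. Their coordinates
$x_e,y_e$ are linear forms in the polynomial ring $P(M)=GF(2)[\xi,\eta]$.
Squaring such a form merely squares its variables, so orthogonality gives
\begin{equation}\label{eq:orth}
\sum_{e\in E}x_e^{\,p}y_e^{\,q}=0\qquad\text{for }p,q\in\{1,2\}.
\end{equation}
We associate with $M$ an ideal and a differential form:
\[
\fa(M)=(x_ey_e\mid e\in E),\qquad \omega(M)=\sum_{e\in E}x_ey_e^2\,dx_e .
\]
Let $\Phi$ be the endomorphism of $P(M)$ that fixes each $\xi_a$ and squares
each $\eta_b$. It fixes $x_e$ and squares $y_e$, so it maps $\fa(M)$ into
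itself. Substitutions that are $GF(2)$-linear in $\xi$ and in $\eta$ separately
commute with $\Phi$ and with the formal differential $d$. In particular, the
choice of bases is immaterial.

\begin{definition}
A \emph{potential} of $M$ is a form $f\in P(M)$ of bidegree $(2,2)$ with
$df=\omega(M)$. We call $M$ \emph{exact} if it has a potential in $\fa(M)$, and
\emph{weakly exact} if it has a potential $f$ with $\Phi f\in\fa(M)$.
\end{definition}

Exact matroids are weakly exact. Over a finite field of characteristic 2, a
polynomial has differential zero if and only if it is a square. So the
potentials of $M$ are obtained from any one of them by adding squares of
bilinear forms.

Suppose $M$ is represented by $(I\ \ B)$ modulo 2, where $B$ is an $X\times Y$
matrix and $E$ is the disjoint union of $X$ and $Y$. We may take the $x_j$ with
$j\in Y$ and the $y_i$ with $i\in X$ as variables. Then $x_i=(Bx)_i$ and
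$y_j=(B^Ty)_j$, so $\fa(M)=\fa(B)$.

\begin{lemma}\label{signs}
The polynomial $c_2(B)$ is a potential of $M$, and $c_4(B)=\Phi c_2(B)$.
Moreover, suppose $B$ is totally unimodular. If $M$ is exact then
$c_2(B)\in\fa(B)$, and if $M$ is weakly exact then $c_4(B)\in\fa(B)$.
\end{lemma}

\begin{proof}
Differentiating \eqref{eq:Q} over the integers and reducing gives
$dQ_i=x_i\,dx_i+\sum_jB_{ij}x_j\,dx_j$. Since $\sum_iB_{ij}y_i^2=y_j^2$, we get
$dc_2(B)=\omega(M)$. The formula for $c_4(B)$ is clear.

Let $B$ be totally unimodular, and let $f$ be a potential such that $f$ or
$\Phi f$ lies in $\fa(B)$. Write $c_2(B)=f+\theta^2$ with
$\theta=\sum\theta_{ij}y_ix_j$. It suffices to prove that $\theta\in\fa(B)$.

The polynomials $f$ and $\Phi f$ agree at points with coordinates in $GF(2)$,
so $f$ vanishes at all such zeros of $\fa(B)$. So does $c_2(B)$, by
Corollary~\ref{points}. Hence the $\theta_{ij}$ sum to zero over every Eulerian
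submatrix of $B$. A zero entry is an Eulerian submatrix, so $\theta$ is
supported on the edges of the bipartite graph of $B$. A chordless cycle of this
graph also determines an Eulerian submatrix, and chordless cycles span the
cycle space of a graph. Therefore $\theta$ is an edge cut:
$\theta_{ij}=B_{ij}(t_i+t_j)$ for some $t\in GF(2)^E$. This says that
$\theta=\sum_et_ex_ey_e$.
\end{proof}

From now on we can forget about signs.

\subsection{Minors and sums}

\begin{lemma}\label{minors}
Every minor of an exact matroid is exact.
\end{lemma}

\begin{proof}
Extend the generic cycle of $M\backslash e$ to a cycle of $M$ by $x_e=0$, and
extend its generic cocycle to a cocycle of $M$ in any linear way. This defines
a substitution $P(M)\to P(M\backslash e)$ that takes $\omega(M)$ to
$\omega(M\backslash e)$ and $\fa(M)$ into $\fa(M\backslash e)$. For $M/e$, put
$y_e=0$ and extend the generic cycle linearly.
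\end{proof}

Let $\mathcal T$ be a tree with a binary matroid $M_v$ at each node $v$, and
let $\hat E=\bigcup E(M_v)$. Suppose each element of $\hat E$ belongs either to
just one $M_v$, or to exactly two, at adjacent nodes. The set
$E(M_v)\cap E(M_w)$ is the \emph{link} of the tree edge $vw$. Let $E$ be the set
of elements that lie in no link. Consider the vectors in $GF(2)^{\hat E}$ that
restrict to a cycle of every $M_v$. Their restrictions to $E$ are the cycles of
a binary matroid $M$, the \emph{sum of the $M_v$ along $\mathcal T$}.

A binary matroid that is not 3-connected is a 1-sum or a 2-sum. That is, it is
the sum of two smaller matroids, each isomorphic to one of its minors, along a
link with at most one element \cite{O}. For 3-connected matroids we use the
tree form of Seymour's theorem.

\begin{theorem}[{\cite{Se}; see \cite[Section 2.2]{AF} and \cite{DK}}]
\label{seymour}
A $3$-connected regular matroid not isomorphic to $R_{10}$ is a sum of graphic
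and cographic matroids along a tree, in which each link is a $3$-element
circuit of both matroids that contain it.
\end{theorem}

\begin{lemma}\label{extend}
Let $M$ be the sum of the $M_v$ along $\mathcal T$. The generic cycle $x$ and
cocycle $y$ of $M$ extend linearly to $\hat E$ so that on each $E(M_v)$ they
restrict to a cycle and a cocycle of $M_v$. For any such extensions,
\[
\omega(M)=\sum_v\omega_v,\quad\text{where }
\omega_v=\sum_{e\in E(M_v)}x_ey_e^2\,dx_e,
\]
and every link $T$ satisfies
\begin{equation}\label{eq:link}
\sum_{t\in T}x_t^{\,p}y_t^{\,q}\in\fa(M)\qquad\text{for }p,q\in\{1,2\}.
\end{equation}
\end{lemma}

\begin{proof}
Cycles extend by definition. A cocycle $w$ of $M$ defines a linear functional
on the space of families $(z^v)$, with $z^v$ a cycle of $M_v$, by taking the
inner product over $E$. This functional vanishes on families that agree on all
links. So it has the form $\sum_tw_t(z^v_t+z^{v'}_t)$, where $t$ runs over the
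elements of links and $v,v'$ are the two nodes containing $t$. The scalars
$w_t$ give the required extension of $w$. To extend $x$ and $y$, extend each
basis vector.

Each element of a link contributes twice to $\sum_v\omega_v$, which gives the
formula for $\omega(M)$. For \eqref{eq:link}, add the equations \eqref{eq:orth}
of all the $M_v$ on one side of the tree edge of $T$. The other links cancel,
and the remaining terms outside $T$ are indexed by elements of $E$.
\end{proof}

\begin{lemma}\label{twosums}
A $1$-sum or $2$-sum of exact matroids is exact. The same holds for weakly
exact matroids.
\end{lemma}

\begin{proof}
The extensions of Lemma~\ref{extend} define substitutions $P(M_v)\to P(M)$. If
the link is $\{t\}$ then $x_ty_t\in\fa(M)$ by \eqref{eq:link}, so in all cases
$\fa(M_v)$ is mapped into $\fa(M)$. The images of potentials of the two parts
add up to a potential of $M$, and the substitutions commute with $\Phi$.
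\end{proof}

\section{Sums of graphic and cographic matroids}\label{sec:threesums}

The proof of Lemma~\ref{twosums} does not apply to 3-sums, because the
individual products $x_ty_t$ on a link need not lie in $\fa(M)$. We use
explicit potentials instead.

\begin{proposition}\label{threesums}
Every $3$-connected regular matroid not isomorphic to $R_{10}$ is exact.
\end{proposition}

\begin{proof}
Write $M$ as in Theorem~\ref{seymour}, and extend $x$ and $y$ by
Lemma~\ref{extend}. We write $\equiv$ for congruence modulo $\fa(M)$, and
$f\sim g$ if $f\equiv g+\theta^2$ for some bilinear form $\theta$. Both
relations respect addition. It is enough to find, for each node $v$, a form
$f_v$ of bidegree $(2,2)$ with $df_v=\omega_v$ and $f_v\sim0$. For then
$\sum f_v$ is a potential, and adding a square puts it in $\fa(M)$.

Label the elements of each link $T$ by $1,2,3$. As $T$ is a circuit of both
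matroids containing it, we may add $x_3$ times its incidence vector to $x$. The
links are disjoint, so we may assume that $x_3=0$ on every link. Also
$y_1+y_2+y_3=0$. Put $p_T=x_1y_1$. Then \eqref{eq:link} gives
\begin{equation}\label{eq:three}
p_T\equiv x_2y_2,\qquad x_1^2y_1\equiv x_2^2y_2,\qquad
p_Ty_3\equiv x_1y_1^2+x_2y_2^2\equiv0 .
\end{equation}
In the two cases below, $T$ and $T'$ range over the links contained in
$E(M_v)$.

\medskip\noindent
\emph{Case 1: $M_v$ is the cycle matroid of a graph $H$.} There are linear
forms $a_u$, for $u\in V(H)$, such that $y_e=a_u+a_w$ for each edge $e=uw$. Put
\[
g=\sum_{e=uw}x_e^2a_ua_w,\qquad h=\sum_{e<e'}x_ey_ex_{e'}y_{e'},
\]
with both sums over $E(H)$. The vector $(x_e^2)$ sums to zero at each vertex, so
\[
dg=\sum_{e=uw}x_e^2\,(y_e\,dy_e+a_u\,da_u+a_w\,da_w)=\sum_ex_e^2y_e\,dy_e .
\]
Since $\sum_ex_ey_e=0$, we have $dh=\sum_ex_ey_e\,d(x_ey_e)=\omega_v+dg$. So
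$f_v=g+h$ has differential $\omega_v$.

An edge $e=uw$ outside the links contributes
$x_e^2a_u^2+x_e^2y_ea_u\sim0$ to $g$. A link is a triangle of $H$. If $u$ is the
common end of its edges 1 and 2, it contributes
\[
a_u^2(x_1+x_2)^2+a_u(x_1^2y_1+x_2^2y_2)\sim0
\]
by \eqref{eq:three}. Thus $g\sim0$. To handle $h$, partition $E(H)$ into links
and single edges. The sum of $x_ey_e$ over each part lies in $\fa(M)$, so modulo
$\fa(M)$ only pairs within a part matter. Hence $h\equiv\sum_Tp_T^2\sim0$.

\medskip\noindent
\emph{Case 2: $M_v$ is the cocycle matroid of a graph $H$.} Now $x_e=a_u+a_w$
for $e=uw$, and $y$ sums to zero at each vertex. The computation of $dg$, with
$x$ and $y$ interchanged, shows that
\[
f_v=\sum_{e=uw}y_e^2a_ua_w
\]
has differential $\omega_v$. As before, each edge outside the links contributes
a term $\sim0$.

A link $T$ is an edge cut of $H$. Let $U$ be one of its sides, and for $t\in T$
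let $u_t$ be the end of $t$ in $U$. By \eqref{eq:three} the contribution of $T$
is
\[
\sum_{t\in T}y_t^2a_{u_t}(a_{u_t}+x_t)\sim x_1y_1^2a_{u_1}+x_2y_2^2a_{u_2}
\equiv p_T\sum_{t\in T}y_ta_{u_t}.
\]
Multiply the equation of $y$ at each vertex $u\in U$ by $a_u$, and add. This
shows that the last sum equals the sum of $x_ey_e$ over the edges with both
ends in $U$. Every edge of another link $T'$ lies within one side of $T$. Let
$\epsilon(T,T')=1$ if the edges $1',2'$ of $T'$ lie on opposite sides of $T$,
and let $\epsilon(T,T')=0$ otherwise. We obtain
\[
f_v\sim\sum_{T}\sum_{T'\neq T}\epsilon(T,T')\,p_Tp_{T'} .
\]

It remains to show that $p_Tp_{T'}\equiv0$ when $\epsilon(T,T')=1$ and
$\epsilon(T',T)=0$. In this situation one side $U$ of $T$ contains exactly one
edge $e$ of $T'$, and $e\in\{1',2'\}$. Also, one side $U'$ of $T'$ contains
neither of the edges $1,2$ of $T$. The edge cut determined by $U\cap U'$ is then
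$\{e\}$ or $\{e,3\}$. So $y_e=0$ or $y_e=y_3$, and in both cases
$p_Tp_{T'}\equiv p_Ty_ex_e\equiv0$ by \eqref{eq:three}.
\end{proof}

\section{The matroid $R_{10}$}\label{sec:R10}

The one remaining building block is the reason for the exponent 4 in
Theorem~\ref{main}. The necessary calculation can be done by hand after
diagonalizing a group of nine symmetries.

\subsection{Coordinates}

The matroid $R_{10}$ is isomorphic to its dual, and is represented by the
incidence matrix of $K_{3,3}$ with a column of ones appended \cite{O}. So we may
take its ground set to be $GF(3)^2\cup\{\infty\}$, and its cycles to be the
vectors
\[
x_{(p_1,p_2)}=\sigma(p_1)+\tau(p_2),\qquad
x_\infty=\sum_{t\in GF(3)}(\sigma(t)+\tau(t)),
\]
where $\sigma$ and $\tau$ are functions from $GF(3)$ to $GF(2)$.

Extend scalars to $GF(4)=GF(2)(\zeta)$, and extend $d$ and $\Phi$ linearly over
$GF(4)$. Identify $GF(3)^2$ with $GF(9)=GF(3)(i)$, where $i^2=-1$, and let
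$g=1-i$. The even powers of $g$ are $\pm1,\pm i$ and the odd powers are
$\pm1\pm i$. For $k$ modulo 8, let $\chi_k(p)=\zeta^{\langle g^k,p\rangle}$,
using the standard inner product on $GF(3)^2$. After a linear change of
variables, the generic cycle and cocycle are
\[
x_p=u+\sum_{k\text{ even}}z_k\chi_k(p),\quad x_\infty=u,\qquad
y_p=v+\sum_{k\text{ odd}}z_k\chi_k(p),\quad y_\infty=v .
\]
The first formula is the Fourier expansion of the cycles above. The second
describes a 5-dimensional space orthogonal to them.

The only ways to write 1 as an even power of $g$ plus an odd power are
$1=g+g^2=g^3+g^6$. Taking Fourier coefficients of $x_py_p$, we find that the
extension $\fa$ of $\fa(R_{10})$ is generated by $uv$ and the eight polynomials
\[
\rho_k=z_kw_k+z_{k+1}z_{k+2}+z_{k+3}z_{k+6},
\]
where $w_k=v$ for even $k$ and $w_k=u$ for odd $k$.

Give $z_k$ the weight $g^k$ in the additive group of $GF(9)$, and give $u$ and
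$v$ weight 0. Then $\rho_k$ is the sum of all monomials of bidegree $(1,1)$ and
weight $g^k$, and $uv$ is the only such monomial of weight 0. Consider the
monomials
\begin{align*}
\alpha_k&=z_kz_{k+4}w_k^2,& \beta_k&=z_{k+1}z_{k+2}z_{k+4}w_k,\\
\gamma_k&=z_kz_{k+1}z_{k+4}z_{k+5},& \delta_k&=z_{k+3}z_{k+5}z_{k+6}^2 .
\end{align*}
They are distinct, except that $\alpha_{k+4}=\alpha_k$ and
$\gamma_{k+4}=\gamma_k$. Multiplying $\rho_k$ by the three monomials of
$\rho_{k+4}$ gives
\begin{equation}\label{eq:R10}
\alpha_k+\beta_k+\beta_{k+2},\qquad
\beta_{k+4}+\gamma_{k+1}+\delta_k,\qquad
\beta_{k+6}+\gamma_{k+2}+\delta_{k+4}.
\end{equation}
Together with $u^2v^2$, these span the part of $\fa$ of bidegree $(2,2)$ and
weight 0.

Next we need a potential. We have
$y_p^2=v^2+\sum_{j\text{ odd}}z_j^2\chi_j(p)^{-1}$. For odd $j$, the only way to
write $g^j$ as a sum of two elements of $\{0,\pm1,\pm i\}$ is
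$g^{j-3}+g^{j-1}$. Summing over $p$, and noting that the term $uv^2\,du$ cancels
against the contribution of $\infty$, we find that $\omega(R_{10})=df$ for
\[
f=v^2(z_0z_4+z_2z_6)+\sum_{j\text{ odd}}z_{j-3}z_{j-1}z_j^2
=\alpha_0+\alpha_2+\delta_1+\delta_3+\delta_5+\delta_7 .
\]

\subsection{Exactness vs.\ weak exactness}

\begin{proposition}\label{notexact}
$R_{10}$ is not exact.
\end{proposition}

\begin{proof}
Let $\ell$ be the linear functional with the following values, and with value 0
on every other monomial.
\[
\begin{array}{c|cccccccc}
k&0&1&2&3&4&5&6&7\\ \hline
\ell(\alpha_k)&1&1&0&0&1&1&0&0\\
\ell(\beta_k)&0&0&1&1&1&1&0&0\\
\ell(\gamma_k)&1&0&0&0&1&0&0&0\\
\ell(\delta_k)&1&1&0&1&0&0&1&0
\end{array}
\]
The table shows that $\ell$ vanishes on the polynomials \eqref{eq:R10}. It is
supported in bidegree $(2,2)$ and weight 0, so it vanishes on $\fa$. It also
vanishes on squares, since none of the listed monomials is a square. But
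$\ell(f)=1$. Hence $\ell$ takes the value 1 on every potential.
\end{proof}

\begin{proposition}\label{weakexact}
$R_{10}$ is weakly exact.
\end{proposition}

\begin{proof}
We work modulo $\fa$. The second and first relations in \eqref{eq:R10} give
\[
\delta_1+\delta_3+\delta_5+\delta_7\equiv\beta_1+\beta_3+\beta_5+\beta_7
\equiv\alpha_1+\alpha_5=0 .
\]
So $f\equiv v^2q$, where $q=z_0z_4+z_2z_6$. As $\Phi$ fixes $q$ and squares
$v=y_\infty$, we have $\Phi f\equiv v^4q$.

Let $q'=z_1z_5+z_3z_7$. Using $\rho_0$, and then $\rho_2$ and $\rho_6$, we get
\[
v^2z_0\equiv v(z_1z_2+z_3z_6)\equiv
z_1(z_3z_4+z_5z_0)+z_3(z_7z_0+z_1z_4)=q'z_0 .
\]
Shifting all indices by 2 gives $v^2z_2\equiv q'z_2$. Thus $v^2q\equiv qq'$.

For odd $k$, the generators $\rho_k$ and $uv$ give
$vz_{k+1}z_{k+2}\equiv vz_{k+3}z_{k+6}$. Apply this with $k=j-2$ and then with
$k=j+2$, where $j$ is odd:
\[
vz_{j-1}z_jz_{j+3}\equiv vz_{j+1}z_{j+4}z_{j+3}\equiv vz_{j+1}z_{j+5}z_j .
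\]
This says that $vqz_j\equiv0$. Consequently $v^3q\equiv vqq'\equiv0$, and so
$\Phi f\in\fa$.

Finally, write $f=f_0+\zeta f_1$ with $f_0,f_1\in P(R_{10})$. The form
$\omega(R_{10})$, the ideal $\fa$ and the maps $d$ and $\Phi$ are all defined
over $GF(2)$. So $f_0$ is a potential and $\Phi f_0\in\fa(R_{10})$.
\end{proof}

\section{Characterizations of regular matroids}\label{sec:proof}

We can now assemble the results stated in the introduction.

\begin{proof}[Proof of Theorem~\ref{main}]
If $c_2(B)$ or $c_4(B)$ lies in $\fa(B)$, then $B$ is totally unimodular by
Corollary~\ref{points}. If $c_2(B)\in\fa(B)$ then $M$ is also exact, so it has
no $R_{10}$ minor by Lemma~\ref{minors} and Proposition~\ref{notexact}.

Conversely, let $B$ be totally unimodular. Then $M$ is regular, and it is built
by 1-sums and 2-sums from matroids isomorphic to 3-connected minors of $M$. By
Propositions~\ref{threesums} and \ref{weakexact} all of these are weakly exact,
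and those other than $R_{10}$ are exact. By Lemma~\ref{twosums}, $M$ is weakly
exact, and it is exact if it has no $R_{10}$ minor. Lemma~\ref{signs} completes
the proof.
\end{proof}

Corollary~\ref{regular} follows, because a binary matroid represented by
$(I\ \ B)$ is regular if and only if $B$ has a totally unimodular signing
\cite{O}.

\begin{proof}[Proof of Corollary~\ref{levels}]
By de Fraysseix's theorem \cite{F}, $G$ is a circle graph if and only if $M$ is
planar. So Theorem~\ref{circle} settles level 1. The orientations of $G$ are the
matrices
\[
A=\begin{pmatrix}0&B\\-B^T&0\end{pmatrix},
\]
where $B$ is a signing of the $X\times Y$ bipartite adjacency matrix of $G$. We
have $c_r(A)=c_r(B)+c_r(-B^T)$, with the two summands in disjoint sets of
variables, and $\fb(A)$ contains both $\fa(B)$ and $\fa(-B^T)$. Setting $x_i=0$
for $i\in X$ and $y_j=0$ for $j\in Y$ takes $c_r(A)$ to $c_r(B)$ and $\fb(A)$ to
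$\fa(B)$, and a similar substitution isolates $-B^T$. So $c_r(A)\in\fb(A)$ if
and only if $c_r(B)\in\fa(B)$ and $c_r(-B^T)\in\fa(-B^T)$. Transposition
preserves total unimodularity, and $R_{10}$ is isomorphic to its dual. The
remaining cases therefore follow from Theorem~\ref{main} and
Corollary~\ref{points}.
\end{proof}

\section{Recognition}\label{sec:recognition}

We use the following standard facts \cite{BDHM,HRV}. The class $\ParL$ is
contained in $\mathrm{NC}^2$ and is closed under logspace Turing reductions.
Rank, matrix inversion and solvability of linear systems over $GF(2)$ are
computable in $\ParL$. Deciding the parity of the number of paths between two
given vertices of an acyclic digraph is $\ParL$-complete.

\begin{proof}[Proof of Corollary~\ref{complexity}]
The system \eqref{eq:system} with $r=4$ can be written down in logarithmic
space, so Theorem~\ref{main} puts total unimodularity in $\ParL$. Given any
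matrix over $GF(2)$, rank computations and an inversion produce a representation
of its matroid in the form $(I\ \ B)$. Corollary~\ref{regular} then puts
regularity in $\ParL$.

For hardness, let $D$ be the adjacency matrix of an acyclic digraph with
vertices $s$ and $t$. The parity $\pi$ of the number of paths from $s$ to $t$ is
the $s$ coordinate of $(I+D)^{-1}e_t$, where $e_t$ is a unit vector. Consider
the following homogeneous equations over $GF(2)$, in scalars $p_k$, $p_{kl}$,
$o$ and vectors $z^k$, where $k,l\in\{1,2,3\}$:
\[
p_{kl}=p_k+p_l\ \ (k<l),\qquad (I+D)z^k=p_ke_t,\qquad o=z^1_s+z^2_s+z^3_s .
\]
Let $M$ be the matroid of their coefficient matrix. The solutions are
parametrized by $p_1,p_2,p_3$, so $M^*$ is represented by the coordinates of a
solution, viewed as linear forms in these three parameters. All six forms $p_k$
and $p_k+p_l$ occur, each coordinate of $z^k$ is $0$ or $p_k$, and
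$o=\pi(p_1+p_2+p_3)$. Thus the simplification of $M^*$ is $M(K_4)$ if $\pi=0$,
and the Fano matroid if $\pi=1$.
\end{proof}

We end with the case that remains open. The level is at most 4 for both
classical families of graphs with principally unimodular orientations, but we
have not proved any bound for such graphs in general. Is there a fixed $r$ such
that $c_r(A)\in\fb(A)$ for every principally unimodular orientation $A$? By
Theorem~\ref{camionPU}, a positive answer would put the recognition of
principally unimodular skew-symmetric matrices in $\ParL$ as well. Our proof
does not extend directly, because we have no counterpart of
Theorem~\ref{seymour} for regular delta-matroids.

\end{document}
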